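\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Bernstein-type inequalities for harmonic polynomials on convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the asymptotically best constant in Bernstein's inequality for harmonic polynomials on an arbitrary convex body in $\bR^d$, at every boundary point that can be touched by a ball from inside. In the plane this constant is the normal derivative of Green's function. In space its role is taken by a star-shaped set in the tangent hyperplane, which comes from a plurisubharmonic extremal function on the complex null cone. This set determines all local limits of bounded harmonic polynomials, and with them the best constants for all derivatives. On bodies with $C^{1,1}$ boundary its normalized volume is a probability density, which gives the asymptotics of the Christoffel functions and the limit distribution of the harmonic Fekete points. In general it differs from the Newtonian equilibrium density.

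Classification (MSC 2020): 41A17, 31B05, 32U35, 41A63, 42C05
\end{abstract}

\section*{Introduction}

Let $d\ge2$, $m:=d-1$, and let $K\subset\bR^d$ be a convex body, that is, a compact convex set with nonempty interior. We write $\cH_n$ for the complex valued harmonic polynomials of degree at most $n$, $\|\cdot\|_K$ for the supremum norm on $K$, and $\zeta\cdot y=\sum\zeta_jy_j$ also for complex vectors. We call $x\in\partial K$ \emph{regular} if it belongs to a closed ball of positive radius contained in $K$. At such a point $\nu=\nu(x)$ is the outer unit normal and $T_x:=\nu^\perp$. Almost every boundary point is regular by Alexandrov's theorem, and all of them are if $\partial K$ is $C^{1,1}$.

In the complex plane the best Bernstein factors are given by potential theory. Nagy and Totik \cite[Theorems 1.3 and 1.4]{NT05} proved that on a set bounded by $C^2$ Jordan curves the smallest constant in
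\begin{equation}\label{eq:NT}
|P_n'(x)|\le(1+o(1))\,n\,b\,\|P_n\|
\end{equation}
is the normal derivative $b=\partial g(x,\infty)/\partial\nu$ of Green's function of the exterior. Kalmykov and Nagy \cite{KN15} showed that on an analytic arc it is the larger of the two normal derivatives. This was extended to $C^2$ arcs and rational functions in \cite{KNT17}; see also the survey \cite{KNT21}.

In space, the counterparts of complex polynomials are the harmonic ones. Szeg\H o \cite{Sze40} found the best bound for their gradient on the ball in $\bR^3$ (see also \cite{SS41}), and Skiba and Zakharyuta \cite{SZ07} studied their transfinite diameter and Chebyshev constants. We know of no analogue of the sharp form of \eqref{eq:NT} for $d\ge3$, apart from what follows from the case of the ball. The planar proofs multiply and compose polynomials and use that $\log|P|$ is subharmonic. None of this is available for harmonic polynomials.

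Our approach is to do the potential theory on the dual side. The Laplace transform of a measure annihilating $\cH_n$ is holomorphic on the null cone
\[
N:=\{\zeta\in\bC^d\setminus\{0\}:\ \zeta\cdot\zeta=0\}
\]
and vanishes to order $n+1$ at its vertex. This suggests the following substitute for Green's function. Put $H_K(\zeta):=\max_{y\in K}\re\zeta\cdot y$. Let $\cU_K$ be the set of plurisubharmonic (psh) functions $u$ on $N$ such that $u\le H_K$ and $u(\zeta)\le\log|\zeta|+O(1)$ as $\zeta\to0$, and let
\[
G_K(\zeta):=\sup\{u(\zeta):\ u\in\cU_K\}.
\]
For a regular point $x$ and a unit vector $\theta\in T_x$ define
\begin{align*}
\rho_K(x,\theta)&:=\inf\{t>0:\ G_K(\zeta)\ge\re\zeta\cdot x\text{ for all }\zeta\in N\text{ near }t(\nu+i\theta)\},\\
S_K(x)&:=\{t\theta:\ \theta\in T_x,\ |\theta|=1,\ 0\le t\le\rho_K(x,\theta)\}.
\end{align*}
We will see that $\rho_K(x,\cdot)$ is finite, positive, even and continuous. If $K$ is strictly convex, then $\rho_K(x,\theta)$ is simply the first $t$ for which $G_K=H_K$ at $t(\nu+i\theta)$.

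We can now state the main result.

\begin{thm}\label{thm:main}
Let $K\subset\bR^d$ be a convex body, $x\in\partial K$ a regular point and $v\in T_x$ a unit vector. Then every $U\in\cH_n$ satisfies
\[
|\partial_vU(x)|\le(1+o(1))\,n\,\|U\|_K\max_{\xi\in S_K(x)}\xi\cdot v,
\]
where the term $o(1)$ depends only on $K$, $x$ and $n$.
\end{thm}

The constant cannot be improved for any body, point or direction.

\begin{thm}\label{thm:sharp}
For $K$, $x$, $v$ as above there are real $U_n\in\cH_n\setminus\{0\}$, $n=1,2,\dots$, with
\[
|\partial_vU_n(x)|\ge(1-o(1))\,n\,\|U_n\|_K\max_{\xi\in S_K(x)}\xi\cdot v .
\]
\end{thm}

Both theorems are part of a complete description of bounded harmonic polynomials near $x$. By the spectrum of a bounded function we mean the support of its Fourier transform. Let $\cB_K(x)$ be the set of harmonic functions $f$ on $\bR^d$ such that $|f(y)|\le1$ for $y\cdot\nu\le0$ and the spectrum of $f|_{T_x}$ lies in $S_K(x)$. It contains the functions
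\[
e_\xi(y):=\exp(i\xi\cdot y+|\xi|\,\nu\cdot y),\qquad \xi\in S_K(x).
\]

\begin{thm}\label{thm:limits}
Let $x$ be a regular point of $K$. If $U_n\in\cH_n$ and $\|U_n\|_K\le1$, then the functions $y\mapsto U_n(x+y/n)$ form a normal family in $\bC^d$, and all their limit functions belong to $\cB_K(x)$. Conversely, every $f\in\cB_K(x)$ is the limit of such a sequence, with $n$ running through all positive integers. Hence, for every homogeneous polynomial $P$ of degree $j$,
\[
\lim_{n\to\infty}\frac1{n^j}\sup_{U\in\cH_n}\frac{|P(\partial)U(x)|}{\|U\|_K}=\max_{f\in\cB_K(x)}|P(\partial)f(0)|.
\]
\end{thm}

The proofs are uniform in $x$, and this gives the asymptotic solution of Szeg\H o's gradient problem for smooth convex bodies.

\begin{cor}\label{cor:Markov}
Let $\partial K$ be $C^{1,1}$. Then $\rho_K$ is continuous in $(x,\theta)$, the $o(1)$ in Theorem \ref{thm:main} is uniform in $x$, and
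\[
\lim_{n\to\infty}\frac1n\sup_{U\in\cH_n\ \mathrm{real}}\frac{\|\nabla U\|_K}{\|U\|_K}
=\max\{|\nabla f(0)|:\ x\in\partial K,\ f\in\cB_K(x)\ \mathrm{real}\}.
\]
\end{cor}

In the plane, the constant in \eqref{eq:NT} is $2\pi$ times the equilibrium density. The next theorem identifies the equilibrium density for harmonic polynomials in space. Here $\sigma$ is the surface measure and $\vol$ is the $m$-dimensional volume. A \emph{Fekete set} of order $n$ is a set of $\dim\cH_n$ points $x_j\in K$ maximizing $|\det(U_i(x_j))|$, where $(U_i)$ is a basis of $\cH_n$.

\begin{thm}\label{thm:eq}
Let $K$ be a convex body with $C^{1,1}$ boundary, and put
\[
\omega_K(x):=\frac{m!}{2(2\pi)^m}\vol S_K(x).
\]
\begin{enumerate}
\item[(a)] Let $w>0$ be continuous on $\partial K$ and let $k_n$ be the reproducing kernel of $\cH_n$ in $L^2(w\,d\sigma)$. Uniformly for $x\in\partial K$ and bounded $a,b\in\bR^d$,
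\[
\lim_{n\to\infty}\frac1{n^m}k_n\Big(x+\frac an,x+\frac bn\Big)=\frac1{(2\pi)^mw(x)}\int_{S_K(x)}e_\xi(a)\overline{e_\xi(b)}\,d\xi .
\]
In particular $k_n(x,x)/\dim\cH_n\to\omega_K(x)/w(x)$, and $\omega_K\,d\sigma$ is a probability measure.
\item[(b)] The normalized counting measures of Fekete sets of order $n$ converge weakly to $\omega_K\,d\sigma$.
\end{enumerate}
\end{thm}

\noindent Remark. For a convex $C^2$ curve, $\rho_K$ is the constant in \eqref{eq:NT}. For $d=3$, however, $\omega_K$ is in general not the density of the Newtonian equilibrium measure. Both facts are shown in Section \ref{sec:ex}. Convexity is essential to our proof, and nonconvex bodies are not treated here.

\section{A gradient inequality on the ball}

The following non-sharp form of Szeg\H o's inequality is known, see e.g.\ the appendix of \cite{DM22}. We include a short proof.

\begin{lem}\label{lem:ball}
If $D$ is a closed ball of radius $r$ and $f\in\cH_n$, then $\|\nabla f\|_D\le C_d\,(n/r)\|f\|_D$.
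\end{lem}

\begin{proof}
Let $D$ be the unit ball and $\|f\|_D=1$. On circles centered at $0$, $f$ is a trigonometric polynomial of degree at most $n$. By the classical Bernstein inequality, its angular derivatives are bounded by $n$ and its spherical Laplacian by $mn^2$. For $|y|=1$, the function $g(s)=f(e^sy)$ therefore satisfies $|g''+(d-2)g'|\le mn^2$ for $s\le0$. Landau's inequality $\|g'\|^2\le4\|g\|\|g''\|$ on the half-line gives $\|g'\|\le Cn$. This bounds $\nabla f$ on the sphere, and hence in $D$.
\end{proof}

Write $y=(y',y_d)\in\bR^m\times\bR$ and $\Pi:=\{y_d\le0\}$. Fix $r_0,R_0>0$, and let $D_0$ be the closed ball with center $(0,-r_0)$ and radius $r_0$. Let $\cK$ be the set of convex bodies with
\[
D_0\subset K\subset\Pi\cap\{|y|\le R_0\},
\]
with the Hausdorff metric. A rigid motion takes a body with a regular point $x$ into such a class, with $x=0$ and $T_x=\bR^m$. For $K\in\cK$ we omit $x$ and write $\rho_K(\theta)$, $S_K$, $\cB_K$.

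We work with $f(y)=U(y/n)$ on $nK$ rather than with $U$ on $K$. Suppose that $K_n\in\cK$, $f_n\in\cH_n$ and $\|f_n\|_{nK_n}\le1$. Iterating Lemma \ref{lem:ball} and using Taylor's formula, we get
\begin{equation}\label{eq:normal}
\|\partial^\alpha f_n\|_{nD_0}\le C^{|\alpha|},\qquad |f_n(y)|\le e^{C|y|}\quad(y\in\bC^d).
\end{equation}
So $(f_n)$ is a normal family in $\bC^d$. The balls $nD_0$ exhaust the interior of $\Pi$, hence every limit function is harmonic and bounded by $1$ in $\Pi$. In $\Pi$ it is the Poisson integral of its values on $\bR^m$, so these values determine it everywhere.

\section{A Green's function on the null cone}

A vector belongs to $N$ exactly when its real and imaginary parts are orthogonal and have the same positive length. So $N$ is a complex manifold of dimension $m$ on which real orthogonal maps and dilations act transitively. It is connected for $d\ge3$, and it consists of two punctured lines for $d=2$. For $\zeta\in N$, all powers $(\zeta\cdot y)^j$ are harmonic in $y$.

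The function $H_K$ is convex on $\bC^d$, hence psh. By definition, $G_K$ increases with $K$, is unchanged when the same orthogonal map is applied to $K$ and $\zeta$, and satisfies
\[
G_{K+a}(\zeta)=G_K(\zeta)+\re\zeta\cdot a,\qquad G_{tK}(\zeta)=G_K(t\zeta),\qquad G_K(\bar\zeta)=G_K(\zeta).
\]
For a complex measure $\mu$ put $\cL\mu(\zeta):=\int e^{\zeta\cdot y}d\mu(y)$. Part (d) below replaces the Bernstein--Walsh estimate.

\begin{prop}\label{prop:G}
For every convex body $K$ the following hold.
\begin{enumerate}
\item[(a)] $G_K(\zeta)\le\log|\zeta|+\max_K|y|$ for $|\zeta|\le1$.
\item[(b)] $G_K(t\zeta)\ge G_K(\zeta)+(t-1)H_K(\zeta)$ for $t\ge1$.
\item[(c)] $G_K(\zeta)$ is finite and jointly continuous in $(K,\zeta)$, and $G_K\in\cU_K$.
\item[(d)] If a measure $\mu$ on $nK$ annihilates $\cH_n$, then $|\cL\mu|\le\|\mu\|e^{nG_K}$ on $N$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) For $u\in\cU_K$ and $|\zeta|=1$, apply the maximum principle to $u(\lambda\zeta)-\log|\lambda|$ in $0<|\lambda|\le1$.

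(b) If $u\in\cU_K$, then $u(\zeta/t)+(1-1/t)H_K(\zeta)$ is in $\cU_K$.

(c) We may assume that $0$ is an interior point of $K$. Then $H_K\ge c|\zeta|$, so $u_0:=2\log|\zeta|-C$ is in $\cU_K$ for large $C$, and $G_K$ is finite. If $u\in\cU_K$ and $t>1$, then $\big(u(t\zeta)+(t-1)u_0(\zeta)\big)/(2t-1)$ is in $\cU_K$ too. Together with (b) this gives
\[
0\le G_K(t\zeta)-G_K(\zeta)\le(t-1)\big(2H_K(\zeta)-u_0(\zeta)\big),
\]
so $G_K$ is continuous along rays. Now let $(K_j,\zeta_j)\to(K,\zeta)$. Write $\zeta_j=t_jg_j\zeta$ with $t_j\to1$ and orthogonal $g_j\to I$. Then $G_{K_j}(\zeta_j)=G_{K_j'}(\zeta)$, where $K_j'=t_jg_j^{-1}K_j\to K$. For $t>1$ and large $j$ we have $t^{-1}K\subset K_j'\subset tK$, so this value lies between $G_K(\zeta/t)$ and $G_K(t\zeta)$. This proves continuity. A continuous supremum of psh functions is psh, so $G_K\in\cU_K$ by (a).

(d) Since $\mu$ annihilates $(\zeta\cdot y)^j$ for $j\le n$, we have $\cL\mu(\zeta)=O(|\zeta|^{n+1})$ as $\zeta\to0$ in $N$. Hence $\frac1n\log(|\cL\mu|/\|\mu\|)\in\cU_K$.
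\end{proof}

In the rest of this section $K\in\cK$. Then
\[
0\le H_0(\zeta):=H_{D_0}(\zeta)=r_0\big(|\zeta|/\sqrt2-\re\zeta_d\big)\le H_K(\zeta)\qquad(\zeta\in N),
\]
and $H_0$ is smooth and strictly psh. We use the holomorphic chart
\[
\zeta(z):=\big(iz,\sqrt{z\cdot z}\big),\qquad z\in Z:=\{\xi+i\eta\in\bC^m:\ |\eta|<|\xi|\},
\]
where $q(z):=\re\sqrt{z\cdot z}>0$. We identify $Z$ with its image in $N$, and write $G_K(z)$ for $G_K(\zeta(z))$, etc. Note that $e^{\zeta(\xi)\cdot y}=e_\xi(y)$ for real $\xi$, and
\begin{equation}\label{eq:H}
\begin{gathered}
H_K(z)=\max_{y\in K}\big(q(z)y_d-\eta\cdot y'\big)\le R_0|\eta|,\\
H_0(z)=r_0\Big(\sqrt{q(z)^2+|\eta|^2}-q(z)\Big).
\end{gathered}
\end{equation}

By Proposition \ref{prop:G}(b), $G_K\ge0$ in a complex neighborhood of $t\theta$ for every $t>\rho_K(\theta)$. The function $\rho_K$ is even because $G_K(\bar\zeta)=G_K(\zeta)$, and it is positive by Proposition \ref{prop:G}(a). Moreover,
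\begin{equation}\label{eq:rho}
\rho_K\le1/r_0 .
\end{equation}
Indeed, let $\Lambda(s)=1+\log s$ for $s\le1$ and $\Lambda(s)=s$ for $s\ge1$. Then $\Lambda(r_0|\zeta|/\sqrt2)-r_0\re\zeta_d$ is in $\cU_K$, and it equals $H_0$ for $|\re\zeta|\ge1/r_0$.

We need to know how $G_K$ behaves on the two sides of the boundary of $S_K$. Both sides are handled by a gluing lemma. For a ball $B\subset\bC^m$, $tB$ denotes the concentric ball with $t$ times the radius.

\begin{lem}\label{lem:glue}
Let $B\subset Z$ be a closed ball and $\eps>0$. There is $\alpha>0$ with the following property. If $K\in\cK$, and $\psi$ is continuous on $B$, psh inside $B$, and $\psi\le\min(H_K,G_K+\alpha)$ on $B$, then
\[
G_K((1+\eps)z)\ge\psi(z)+\eps H_0(z),\qquad z\in\tfrac12B.
\]
\end{lem}

\begin{proof}
Take a smooth $0\le\beta\le1$ with compact support in the interior of $B$ and $\beta=1$ on $\frac12B$. Choose $\alpha$ so small that $\eps H_0+2\alpha\beta$ is psh. Put
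\[
u:=\max\big(G_K+\eps H_0,\ \psi-2\alpha+2\alpha\beta+\eps H_0\big)\ \text{ on }B,
\]
and $u:=G_K+\eps H_0$ on the rest of $N$. Near $\partial B$ the first term of the maximum is the larger one, so $u$ is psh. Also $u\le(1+\eps)H_K$. Thus $u(\zeta/(1+\eps))$ is in $\cU_K$, and the claim follows.
\end{proof}

\begin{prop}\label{prop:out}
Let $K\in\cK$ and $\xi_0\in\bR^m\setminus S_K$. There are $t>1$ and a closed ball $B\subset Z$ centered at $\xi_0$ such that $G_{K'}(z/t)\ge0$ for all $z\in B$ and all $K'\in\cK$ close enough to $K$.
\end{prop}

\begin{proof}
Choose $t>1$ with $\xi_0/t^2\notin S_K$. Then $G_K\ge0$ on a closed ball $B'$ centered at $\xi_0/t^2$. Take $\alpha$ from Lemma \ref{lem:glue} for $B'$ and $\eps=t-1$. For $K'$ near $K$ we have $G_{K'}\ge-\alpha$ on $B'$. The lemma with $\psi=0$ gives $G_{K'}(tz)\ge0$ for $z\in\frac12B'$. Take $B:=\{t^2z:z\in\frac12B'\}$.
\end{proof}

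Put $S_K^\circ:=\{t\theta:\ 0<t<\rho_K(\theta)\}$. If $\partial K$ has flat pieces, $G_K$ may vanish at points of $S_K^\circ$. The next proposition shows that it becomes negative after an imaginary shift.

\begin{prop}\label{prop:in}
Let $K\in\cK$ and $\xi_0\in S_K^\circ$. There are $\kappa>0$, $0<r<|\xi_0|/4$ and $\eta_0\in\bR^m$ such that
\begin{equation}\label{eq:in}
R_0|\eta_0|+\kappa|\eta_0|^2<\kappa r^2,\qquad
\max_{|\xi-\xi_0|\le r}G_K(\xi+i\eta_0)<-\kappa|\eta_0|^2 .
\end{equation}
\end{prop}

\begin{proof}
Let $\theta=\xi_0/|\xi_0|$, and choose $\eps>0$ with $(1+\eps)|\xi_0|<\rho_K(\theta)$. The gradient $\nabla_\xi q$ equals $\theta$ at $\xi_0$. So there is a closed ball $B$ centered at $\xi_0$ such that $2B\subset Z$ and $|\nabla_\xi q-\theta|\le1/4$ on $2B$. By \eqref{eq:H} there is $\kappa>0$ with $\eps H_0\ge\kappa|\eta|^2$ on $B$. For small $r>0$ put
\[
\Theta:=\{\tau\in\bR^m:\ |\tau-4r\theta|\le2r\},\qquad \psi(z):=\max_{\tau\in\Theta}G_K(z+\tau)\quad(z\in B).
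\]
This function is continuous and psh. For $\tau\in\Theta$ we have $\tau\cdot\nabla_\xi q\ge2r-6r/4>0$ on $2B$, so $q(z+\tau)\ge q(z)$. Since $y_d\le0$ on $K$, \eqref{eq:H} gives $H_K(z+\tau)\le H_K(z)$. Hence $\psi\le H_K$. Fix $r<|\xi_0|/4$ so small that $\psi\le G_K+\alpha$ on $B$, with $\alpha$ from Lemma \ref{lem:glue}, and that $\xi_1:=\xi_0-4r\theta$ is an interior point of $\frac12B$.

Suppose that no $\eta_0$ satisfies \eqref{eq:in}. Then for every small $\eta$ there is $\xi^*$ with $|\xi^*-\xi_0|\le r$ and $G_K(\xi^*+i\eta)\ge-\kappa|\eta|^2$. If $|\xi-\xi_1|\le r$, then $\xi^*-\xi\in\Theta$, and so $\psi(\xi+i\eta)\ge-\kappa|\eta|^2$. By Lemma \ref{lem:glue}, $G_K((1+\eps)z)\ge0$ in a complex neighborhood of $\xi_1$. Thus $\rho_K(\theta)\le(1+\eps)|\xi_1|$, contrary to the choice of $\eps$.
\end{proof}

Envelopes with a prescribed logarithmic pole appear in the study of partial Bergman kernels, see Ross and Witt Nystr\"om \cite{RW17} and the references there. We do not use their regularity theory, since $H_K$ need not be smooth.

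\section{Representing harmonic polynomials on convex bodies with exponentials}

This section gives a quantitative converse to the observation behind Proposition \ref{prop:G}(d): a measure nearly annihilates harmonic polynomials if its Laplace transform is close on $N$ to a function vanishing to high order. This is a form of Ehrenpreis' fundamental principle \cite{Ehr70}. We derive it from Green's formula, in the spirit of Fokas and Zyskin \cite{FZ02}. We use $\partial_df$ instead of $f$ only to include the case $d=2$.

\begin{prop}\label{prop:rep}
Let $K\in\cK$, $f\in\cH_n$ and $\|f\|_{nK}\le1$. Let $\mu$ be a measure on $nK$, and let $F$ be holomorphic on $N$ with $F(\zeta)=O(|\zeta|^{n+1})$ as $\zeta\to0$. Then
\[
\Big|\int\partial_df\,d\mu\Big|\le Cn^{2d+2}\sup_{\zeta\in N}\frac{|\cL\mu(\zeta)-F(\zeta)|}{(1+|\zeta|)^3e^{nH_K(\zeta)}},
\]
where $C$ depends only on $d$, $r_0$, $R_0$.
\end{prop}

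\begin{proof}
Let $K^+$ be the closed $1/n$-neighborhood of $nK$. It is convex and has $C^1$ boundary. By Wilhelmsen's Markov inequality \cite{Wil74}, on a convex body of minimal width $\ell$ the directional derivatives of a polynomial of degree at most $n$ are bounded by $4n^2/\ell$ times its norm. For $nK$ this factor is at most $2n/r_0$. Iteration and Taylor's formula give $|f|\le C$ and $|\nabla f|\le Cn$ on $K^+$.

Let $\Gamma$ be the fundamental solution of $-\Delta$. For a unit vector $\nu$ and $y\cdot\nu<0$, Fourier transformation in $\nu^\perp$ gives
\[
\nabla\Gamma(y)=\frac1{(2\pi)^m}\int_{\nu^\perp}\zeta\,e^{\zeta\cdot y}\frac{d\xi}{2|\xi|},\qquad\zeta=|\xi|\nu+i\xi\in N .
\]
Differentiate Green's representation formula for $f$ in $K^+$ with respect to $y_d$. At each $a\in\partial K^+$ insert the last formula, with the outer normal $\nu=\nu(a)$. This is allowed because, by convexity, $(y-a)\cdot\nu(a)\le-\dist(y,\partial K^+)$ for $y$ inside $K^+$. For such $y$ we obtain
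\begin{align}
\partial_df(y)&=\frac1{(2\pi)^m}\int_{\partial K^+}\int_{\nu(a)^\perp}e^{\zeta\cdot(y-a)}\,\zeta_d\big(\partial_\nu f(a)+|\xi|f(a)\big)\frac{d\xi}{2|\xi|}\,d\sigma(a)\notag\\
&=:\int_Ne^{\zeta\cdot y}\,d\lambda(\zeta).\label{eq:rep}
\end{align}
In the double integral $\re\zeta\cdot a=nH_K(\zeta)+|\xi|/n$. Therefore
\begin{multline}\label{eq:lambda}
\int_N(1+|\zeta|)^3e^{nH_K(\zeta)+|\re\zeta|/(2n)}d|\lambda|\\
\le Cn^m\int_{\bR^m}(1+|\xi|)^3(n+|\xi|)e^{-|\xi|/(2n)}d\xi\le Cn^{2d+2}.
\end{multline}
By Fubini's theorem $\int\partial_df\,d\mu=\int\cL\mu\,d\lambda$. It remains to show that $\int F\,d\lambda=0$, and for this we may assume that $|F|\le\mathrm{const}\,(1+|\zeta|)^3e^{nH_K}$.

Expand $F(t\zeta)=\sum_{j>n}t^jF_j(\zeta)$. Each $F_j$ is holomorphic on $N$ and homogeneous of degree $j$. It is also the restriction of a homogeneous polynomial. Indeed, splitting it into its even and odd parts in $\zeta_d$ gives $F_j=A(\zeta')+\zeta_dA^*(\zeta')$, with $A$ and $A^*$ holomorphic where $\zeta'\cdot\zeta'\ne0$. These functions are locally bounded in $\bC^m\setminus\{0\}$, because $\zeta_d$ is one of the local coordinates on $N$ wherever it vanishes. They are homogeneous of nonnegative degrees. So they extend to entire functions, and these are polynomials.

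The origin is an interior point of $K^+$, so we may differentiate \eqref{eq:rep} there. This gives $\int F_j\,d\lambda=F_j(\partial)\partial_df(0)=0$ for $j>n$. Now consider $I(t):=\int F(t\zeta)\,d\lambda(\zeta)$. Since $H_K\ge0$, for complex $t$ we have
\[
H_K(t\zeta)\le H_K(\zeta)+R_0|\zeta|\dist(t,[0,1]).
\]
By \eqref{eq:lambda}, $I$ is holomorphic in a neighborhood of $[0,1]$. All its Taylor coefficients at $0$ vanish, so $I(1)=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} with Laplace transforms}

\subsection{Auxiliary results}

We use three classical facts. The first is H\"ormander's theorem \cite[Theorem 4.4.2]{Hor90}.

\begin{thm*}
Let $\Omega\subset\bC^m$ be open and pseudoconvex and let $\phi$ be psh in $\Omega$. If $g$ is a $\bar\partial$-closed $(0,1)$-form with $\int_\Omega|g|^2e^{-\phi}<\infty$, then $\bar\partial h=g$ has a solution with
\[
\int_\Omega|h|^2e^{-\phi}(1+|z|^2)^{-2}\le\int_\Omega|g|^2e^{-\phi}.
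\]
\end{thm*}

The second is a pointwise estimate \cite[Lemma 15.1.8]{Hor83}. If $B\subset\bC^m$ is a ball with center $z$ and radius $r$, then
\begin{equation}\label{eq:point}
|h(z)|\le C_m\big(r^{-m}\|h\|_{L^2(B)}+r\sup_B|\bar\partial h|\big).
\end{equation}
Orthogonal maps and dilations act transitively on $N$. Hence \eqref{eq:point} also holds on $N$, with its induced metric and a uniform constant, for balls with center $\zeta$ and radius $r\le c|\zeta|$.

The third is Bernstein's inequality for functions of exponential type. If a bounded function $g$ on $\bR^m$ has compact spectrum contained in $S$, then
\begin{equation}\label{eq:Bern}
|\partial_vg(0)|\le\|g\|_{\bR^m}\sup_{\xi\in S}|\xi\cdot v| .
\end{equation}

Below, $\delta_n$ denotes any quantity that is $O(n^{-j})$ for every $j$, uniformly in $\zeta$.

\subsection{Proof}

We allow the bodies to vary, since this will give uniformity in $x$.

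\begin{prop}\label{prop:upper}
Let $K_n\to K$ in $\cK$, $f_n\in\cH_n$ and $\|f_n\|_{nK_n}\le1$. If $f_n\to f$ along a subsequence, then $f\in\cB_K$.
\end{prop}

\begin{proof}
Let $\xi_0\notin S_K$. We must show that $\xi_0$ is not in the spectrum of $f(\cdot,0)$. We may assume that $\xi_0$ lies on the positive first coordinate axis. Take $t$ and $B$ from Proposition \ref{prop:out}. The function $p:=\zeta_d-i\zeta_1$ equals $2|\xi_0|$ at $\zeta(\xi_0)$, so after shrinking $B$ we have $p\ne0$ on $B$. Fix $1<s<t$, and put
\[
\eps:=1-s/t,\qquad H:=H_{K_n},\qquad u(\zeta):=sG_{K_n}(\zeta/t)+\eps H(\zeta).
\]
This function is psh, and for large $n$
\begin{equation}\label{eq:u}
u\le H\ \text{ on }N,\qquad u\ge\eps H_0\ \text{ on }B,\qquad u\le s\log|\zeta|+C\ \text{ for }|\zeta|\le1 .
\end{equation}

\emph{Step 1: a test measure.} Let $\varphi\in C_c^\infty(\bR^m\cap\frac14B)$ and $\hat\varphi(y')=\int\varphi(\xi)e^{-i\xi\cdot y'}d\xi$. Let $\chi$ be smooth, supported in the unit ball of $\bR^m$, with $\chi(0)=1$. Put $R:=n^{1/3}$, and let $\mu_n$ be the measure $\hat\varphi(y')\chi(y'/R)\,dy'$ on the hyperplane $y_d=-1$. For large $n$ the disc $\{|y'|\le R,\ y_d=-1\}$ lies in $\eps nD_0\subset nK_n$. Hence $R|\re\zeta'|-\re\zeta_d\le\eps nH_0(\zeta)$. We have
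\[
\cL\mu_n(\zeta)=e^{-\zeta_d}R^m\int\varphi(\xi)\,X\big(R(\zeta'-i\xi)\big)\,d\xi,\qquad X(z):=\int\chi(y')e^{z\cdot y'}dy',
\]
and $|X(z)|\le C_j(1+|z|)^{-j}e^{|\re z|}$ for every $j$. So
\[
|\cL\mu_n(\zeta)|\le C_jR^m\big(1+R\dist(-i\zeta',\supp\varphi)\big)^{-j}e^{\eps nH_0(\zeta)} .
\]
If $-i\zeta'\notin\frac12B$, this is at most $\delta_ne^{\eps nH_0}$. The other points of $N\setminus\frac12B$ have the form $(iz,-\sqrt{z\cdot z})$ with $z\in\frac12B$. There $H_0\ge c>0$, so the bound is at most $\delta_ne^{nH_0}$. By \eqref{eq:u} we conclude that
\begin{equation}\label{eq:mu}
|\cL\mu_n|\le\delta_ne^{nH}\ \text{ on }N\setminus\tfrac12B,\qquad|\cL\mu_n|\le\delta_ne^{nu}\ \text{ on }B\setminus\tfrac12B .
\end{equation}

\emph{Step 2: cutting off the Laplace transform.} Take $\beta$ as in the proof of Lemma \ref{lem:glue}, and let $g:=\bar\partial(\beta\,\cL\mu_n)=\cL\mu_n\,\bar\partial\beta$. Then $|g|\le\delta_ne^{nu}$.

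The equation of $N$ is $p\,(\zeta_d+i\zeta_1)+\zeta_2^2+\dots+\zeta_m^2=0$. So the coordinates $(p,\zeta_2,\dots,\zeta_m)$ map $N':=N\cap\{p\ne0\}$ biholomorphically onto the pseudoconvex domain $(\bC\setminus\{0\})\times\bC^{m-1}$. Let $dV'$ be the Lebesgue measure in these coordinates, and $dV$ the induced volume on $N$. The formula for the volume of a holomorphic graph gives $|p|^{-2}dV'=c|\zeta|^{-2}dV$. H\"ormander's theorem with $\phi=2nu+2\log|p|$ now yields $h$ on $N'$ with $\bar\partial h=g$ and
\begin{equation}\label{eq:L2}
\int_{N'}|h|^2e^{-2nu}(1+|\zeta|^2)^{-2}|\zeta|^{-2}\,dV\le\delta_n .
\end{equation}
If $d\ge3$, then $N\setminus N'$ is a proper analytic subset of $N$. Near it $h$ is holomorphic and locally square integrable, so $h$ extends holomorphically across it. If $d=2$, we put $h=0$ on the other component of $N$. In both cases
\[
F:=\beta\,\cL\mu_n-h
\]
is holomorphic on $N$.

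For small $|\zeta|$, use \eqref{eq:point} with $r=c|\zeta|$, together with \eqref{eq:u} and \eqref{eq:L2}. This gives $|h(\zeta)|\le C(n)|\zeta|^{sn+1-m}$. Since $s>1$, for large $n$ we get $F(\zeta)=O(|\zeta|^{n+1})$ as $\zeta\to0$.

For $|\zeta|\ge1/n$, use \eqref{eq:point} with $r=c/n$. The function $nH$ varies by $O(1)$ on such a ball, and $u\le H$. Hence
\[
|h(\zeta)|\le\delta_n(1+|\zeta|)^3e^{nH(\zeta)} .
\]
The same bound holds for $|\zeta|<1/n$, by the maximum principle on complex lines through $0$. In view of \eqref{eq:mu}, it also holds for $\cL\mu_n-F=(1-\beta)\cL\mu_n+h$.

\emph{Step 3: passing to the limit.} Proposition \ref{prop:rep} now gives $\int\partial_df_n\,d\mu_n\to0$. By \eqref{eq:normal}, the functions $\partial_df_n$ are uniformly bounded on $\supp\mu_n$. By dominated convergence,
\[
\int_{\bR^m}\partial_df(y',-1)\,\hat\varphi(y')\,dy'=0 .
\]
Since $f$ is a Poisson integral, $\partial_df(\cdot,-1)$ is the convolution of $f(\cdot,0)$ with an integrable function whose Fourier transform is $|\xi|e^{-|\xi|}$. This multiplier is smooth and nonzero near $\xi_0$. As $\varphi$ was arbitrary, $\xi_0$ is not in the spectrum of $f(\cdot,0)$.
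\end{proof}

With $K_n=K$, this proposition and \eqref{eq:normal} prove the first assertion of Theorem \ref{thm:limits}. Suppose now that Theorem \ref{thm:main} fails. After rescaling and passing to a subsequence, we get $f\in\cB_K$ and a unit vector $v\in\bR^m$ with $|\partial_vf(0)|>\sup_{S_K}\xi\cdot v$. This contradicts \eqref{eq:Bern}, since $S_K=-S_K$. The supremum is a maximum by Proposition \ref{prop:cont} below. \qed

\section{Sharpness}

We first approximate localized versions of the exponentials $e_\xi$.

\begin{lem}\label{lem:beam}
Let $K\in\cK$ and $\xi_0\in S_K^\circ$, and take $\kappa$, $r$ from Proposition \ref{prop:in}. Put
\[
W_{n,\xi_1}(y):=\Big(\frac{\kappa n}\pi\Big)^{m/2}\int_{|\xi-\xi_1|\le r}e_\xi(y)\,e^{-\kappa n|\xi-\xi_1|^2}d\xi .
\]
There are $c,C>0$ such that for all $(K',\xi_1)\in\cK\times\bR^m$ close enough to $(K,\xi_0)$ and all $n$,
\[
\inf_{f\in\cH_n}\|W_{n,\xi_1}-f\|_{nK'}\le Ce^{-cn}.
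\]
\end{lem}

\begin{proof}
By the Hahn--Banach theorem it is enough to estimate $\int W_{n,\xi_1}d\mu$, where $\mu$ is a measure on $nK'$ of norm $1$ annihilating $\cH_n$. This integral equals
\[
\Big(\frac{\kappa n}\pi\Big)^{m/2}\int\cL\mu(\zeta(z))\,e^{-\kappa n(z-\xi_1)\cdot(z-\xi_1)}\,dz_1\wedge\dots\wedge dz_m,
\]
taken over the real ball $|\xi-\xi_1|\le r$. The form is holomorphic, hence closed. The cylinder $\{\xi+is\eta_0:\ |\xi-\xi_1|\le r,\ 0\le s\le1\}$ lies in $Z$, because $|\eta_0|<r<|\xi_0|/4$. By Stokes' theorem we may integrate over its top and its lateral surface instead of its base.

By Proposition \ref{prop:G}(d), the modulus of the integrand at $z=\xi+i\eta$ is at most
\[
\exp\Big(n\big[G_{K'}(z)+\kappa|\eta|^2-\kappa|\xi-\xi_1|^2\big]\Big).
\]
On the lateral surface the bracket is at most $R_0|\eta_0|+\kappa|\eta_0|^2-\kappa r^2<0$, by \eqref{eq:H} and \eqref{eq:in}. On the top it is below a negative constant, by \eqref{eq:in} and Proposition \ref{prop:G}(c).
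\end{proof}

Clearly $|W_{n,\xi_1}|\le1$ in $\Pi$, and $W_{n,\xi_1}\to e_{\xi_1}$ pointwise. Take the approximating polynomials and normalize them. By \eqref{eq:normal} and the identity theorem, for $(K',\xi_1)$ as in the lemma we obtain
\begin{equation}\label{eq:exp}
f_n\in\cH_n,\qquad\|f_n\|_{nK'}\le1,\qquad f_n\to e_{\xi_1}\ \text{ locally uniformly in }\bC^d .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Use \eqref{eq:exp} with $K'=K$ and $\xi_1\in S_K^\circ$, and put $U_n(y):=\im f_n(ny)$. Then $\|U_n\|_K\le1$ and $\partial_vU_n(0)/n\to\xi_1\cdot v$. Now let $\xi_1\cdot v$ approach its supremum and take a diagonal sequence.
\end{proof}

\begin{prop}\label{prop:cont}
The function $\rho_K(\theta)$ is jointly continuous in $K\in\cK$ and $\theta$.
\end{prop}

\begin{proof}
It is upper semicontinuous by Proposition \ref{prop:out}. If $\xi_0\in S_K^\circ$ and $(K',\xi_1)$ is near $(K,\xi_0)$, then $\xi_1\in S_{K'}$ by \eqref{eq:exp} and Proposition \ref{prop:upper}. So it is also lower semicontinuous.
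\end{proof}

In particular, $S_K$ is compact, $S_K^\circ$ is open, and $S_K\setminus S_K^\circ$ has measure zero. For an integrable $\varphi$ with compact support write
\[
E\varphi(y):=\int\varphi(\xi)e_\xi(y)\,d\xi .
\]

\begin{prop}\label{prop:lower}
Let $K_n\to K$ in $\cK$ and $\varphi\in C_c^\infty(S_K^\circ)$. There are $f_n\in\cH_n$, and functions $\varphi_n\to\varphi$ in $C_c^\infty(\bR^m\setminus\{0\})$, such that
\[
\|f_n-E\varphi_n\|_{nK_n}\le Ce^{-cn}
\]
for some $c,C>0$. Consequently $\limsup\|f_n\|_{nK_n}\le\|E\varphi\|_\Pi$, and $f_n\to E\varphi$ locally uniformly in $\bC^d$.
\end{prop}

\begin{proof}
By a partition of unity we may assume that $\varphi$ is supported in a small neighborhood of one point $\xi_0$, to which Lemma \ref{lem:beam} applies. Then $\int\varphi(\xi_1)W_{n,\xi_1}d\xi_1=E\varphi_n$, where $\varphi_n$ is the convolution of $\varphi$ with the truncated Gaussian from that lemma. These Gaussians form an approximate identity, so $\varphi_n\to\varphi$. The distance from $\cH_n$ is a seminorm, so the estimate follows by integrating that of the lemma. The last assertion follows as in \eqref{eq:exp}.
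\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limits}]
Only the converse remains. Let $\mathcal M$ be the set of limits of full sequences $f_n\in\cH_n$ with $\|f_n\|_{nK}\le1$. By \eqref{eq:normal} and a diagonal argument, $\mathcal M$ is compact for locally uniform convergence. So it suffices to approximate a given $f\in\cB_K$ by elements of $\mathcal M$, locally uniformly on $\bR^m$.

Let $Q$ be a Schwartz function with compact spectrum and $|Q|\le Q(0)=1$. For $0<t<1$ and small $\delta>0$ we have
\[
f(ty',0)\,Q(\delta y')=E\varphi(y',0),
\]
where $\varphi$ is smooth and has compact support in the interior of $S_K$. Also $\|E\varphi\|_\Pi\le1$. Cut off $\varphi$ in a small neighborhood of $0$, and multiply it by a constant slightly less than $1$. This changes $E\varphi$ on $\Pi$ by as little as we wish, and it makes $\varphi\in C_c^\infty(S_K^\circ)$ and $\|E\varphi\|_\Pi<1$. Then $E\varphi\in\mathcal M$ by Proposition \ref{prop:lower}. Finally let $\delta\to0$ and $t\to1$.
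\end{proof}

Suppose from now on that $\partial K$ is $C^{1,1}$. Then all boundary points are regular, with a common radius $r_0$. If $x_n\to x$ on $\partial K$, we can move $(K,x_n)$ into $\cK$ by a convergent sequence of rigid motions. The resulting bodies $K_n$ converge to a body in $\cK$ corresponding to $(K,x)$.

\begin{proof}[Proof of Corollary \ref{cor:Markov}]
By this observation, continuity follows from Proposition \ref{prop:cont}. Uniformity follows by repeating the proof of Theorem \ref{thm:main} with varying points $x_n\to x$. The function $|\nabla U|$ attains its maximum on $\partial K$. So Proposition \ref{prop:upper} shows that the upper limit of the left hand side equals $|\nabla f(0)|$ for some $x$ and some real $f\in\cB_K(x)$. By Theorem \ref{thm:limits}, after taking real parts, the lower limit is at least $|\nabla f(0)|$ for every such $x$ and $f$.
\end{proof}

\section{Christoffel functions and Fekete points}

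Here we prove Theorem \ref{thm:eq}. Lemma \ref{lem:ball}, applied at each boundary point, gives
\begin{equation}\label{eq:global}
\|\nabla f\|_{nK}\le C\|f\|_{nK},\qquad f\in\cH_n .
\end{equation}

\begin{proof}[Proof of (a)]
The right hand side is continuous in $(x,a,b)$, so it is enough to prove convergence along convergent sequences $(x_n,a_n,b_n)$. Let $K_n\to K$ be the corresponding bodies in $\cK$. Let $\|f\|_n$ be the $L^2$ norm on $\partial(nK_n)$ with the transplanted weight $w$. The left hand side is the reproducing kernel of $(\cH_n,\|\cdot\|_n)$. By Plancherel's theorem, the right hand side is the reproducing kernel of
\[
PW:=\{E\varphi:\ \varphi\in L^2(S_K)\},\qquad\|f\|^2:=w(x)\int_{\bR^m}|f(y',0)|^2dy' .
\]
The surfaces $\partial(nK_n)$ converge to $\bR^m$ locally in the $C^1$ sense.

Let $f_n\in\cH_n$ and $\|f_n\|_n\le1$. By \eqref{eq:global}, $|f_n|\ge\frac12\|f_n\|_{nK_n}$ on a piece of $\partial(nK_n)$ whose area is bounded below. Hence $\|f_n\|_{nK_n}\le C$. By Proposition \ref{prop:upper} and Fatou's lemma, every limit function lies in the unit ball of $PW$.

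Conversely, the functions $E\varphi$ with $\varphi\in C_c^\infty(S_K^\circ)$ are dense in $PW$. For such a $\varphi$ take $f_n$ and $\varphi_n$ from Proposition \ref{prop:lower}. Integration by parts gives $|E\varphi_n(y)|\le C_j(1+|y|)^{-j}$ in $\Pi$ for every $j$, uniformly in $n$. A convex surface has area $O(R^m)$ inside a ball of radius $R$. It follows that $\|E\varphi_n\|_n\to\|E\varphi\|$, and so $\|f_n\|_n\to\|E\varphi\|$.

These two facts show that the norm of the functional $c_1f(a_n)+c_2f(b_n)$ on $(\cH_n,\|\cdot\|_n)$ tends to the norm of $c_1f(a)+c_2f(b)$ on $PW$. By polarization the kernels converge. The last assertions follow from $\dim\cH_n\sim2n^m/m!$ and $\int k_n(x,x)\,w\,d\sigma=\dim\cH_n$.
\end{proof}

For (b) we bound the local density of the points. This strategy was used on the sphere by Marzo and Ortega-Cerd\`a \cite{MO10}. The dimension count below follows Nitzan and Olevskii \cite{NO12}.

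\begin{proof}[Proof of (b)]
Let $X_n$ be a Fekete set of order $n\ge1$. Its Lagrange polynomials in $\cH_n$ are quotients of determinants, so they have norm $1$ on $K$. By the maximum principle $X_n\subset\partial K$, and by \eqref{eq:global} its points are at least $c/n$ apart.

Fix $0<\delta<1$. By uniform continuity of $\rho_K$ there is $\delta'>0$ such that, for every $x$, the $\delta'$-neighborhood of $S_K(x)$ in $T_x$ lies in $(1+\delta)S_K(x)$. Put
\[
A(x):=(2\pi)^{-m}(1+\delta)^m\vol S_K(x).
\]
Take a Schwartz function $Q$ with $Q(0)=1$ and spectrum in $\{|\xi|\le\delta'\}$. Choose $R$ so large that $\max A\cdot\int_{|y'|>\delta R}|Q|^2\le\delta^2$, and let $V_R$ be the volume of the ball of radius $R$ in $\bR^m$. We claim that for large $n$ and all $x\in\partial K$,
\begin{equation}\label{eq:count}
\#\{a\in X_n:\ |a-x|\le R/n\}\le\frac{(1+\delta)^{m+1}}{1-\delta}A(x)V_R .
\end{equation}

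Suppose this fails along a subsequence, at points $x_n\to x$. Rescale at $x_n$ and pass to a further subsequence. The counted points then converge to distinct points $a_1,\dots,a_M\in\bR^m$ with $|a_j|\le R$, where $M$ is at least the right hand side of \eqref{eq:count}. By Proposition \ref{prop:upper}, their Lagrange polynomials converge to functions $\ell_j\in\cB_K(x)$. The functions
\[
g_j(y'):=\ell_j(y',0)\,Q(y'-a_j)
\]
have spectrum in $(1+\delta)S_K(x)$ and satisfy $g_j(a_i)=\delta_{ij}$. Let $k$ be the reproducing kernel of their span in $L^2(\bR^m)$. The bound on the spectrum gives $k(y',y')\le A(x)$, and so $\|k(a_j,\cdot)\|_{L^2}^2\le A(x)$. The interpolation property gives $k(y',y')=\sum_jg_j(y')k(a_j,y')$. Use the first estimate for $|y'|\le(1+\delta)R$, and the Cauchy--Schwarz inequality for $|y'|>(1+\delta)R$. We obtain
\[
M=\int k(y',y')\,dy'\le(1+\delta)^mA(x)V_R+\delta M,
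\]
a contradiction. So \eqref{eq:count} holds.

Multiply \eqref{eq:count} by a continuous function $\Phi(x)\ge0$ and integrate over $\partial K$. A surface ball of radius $R/n$ has area $(1+o(1))V_Rn^{-m}$, uniformly in its center. Letting $n\to\infty$ and then $\delta\to0$, we get
\[
\limsup_{n\to\infty}\frac1{\dim\cH_n}\sum_{a\in X_n}\Phi(a)\le\int\Phi\,\omega_K\,d\sigma .
\]
So every weak limit of the normalized counting measures is at most $\omega_K\,d\sigma$. Both are probability measures, hence they are equal.
\end{proof}

\section{Examples and comparison with classical potential theory}\label{sec:ex}

\emph{Strictly convex bodies.} Let $K\in\cK$ meet the hyperplane $y_d=0$ only at the origin. We show that $G_K(\xi_0)<0$ for $\xi_0\in S_K^\circ$. Since $H_K=0$ at real points and $G_K(t\theta)=0$ for $t\ge\rho_K(\theta)$, this gives the simpler description of $\rho_K$ stated in the Introduction.

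If $\eta_0=0$ in \eqref{eq:in}, there is nothing to prove. Otherwise consider the subharmonic function
\[
\psi(s):=G_K(\xi_0+s\eta_0)-\kappa|\eta_0|^2\re s^2 .
\]
It is nonpositive on the base of the rectangle $|\re s|\le r/|\eta_0|$, $0\le\im s\le1$, and negative on the other three sides. By Hopf's lemma, $\psi(s)\le-c\im s$ for small $s$ in the upper half-plane. In the lower half-plane $\psi(s)\le o(|s|)$, because the point where the maximum in \eqref{eq:H} is attained tends to $0$ with $\eta$. So the mean of $\psi$ over a small circle around $0$ is negative, and $\psi(0)<0$.

\medskip
\emph{The plane.} Let $d=2$ and let $\partial K$ be $C^2$. Let $b$ be the best constant in \eqref{eq:NT}. Polynomials in $y_1+iy_2$ are harmonic, so $b\le\rho_K$ by Theorem \ref{thm:main}. On one of the two lines of $N$, $\zeta\cdot y$ is a multiple of $y_1+iy_2$. On that line, Proposition \ref{prop:G}(d) holds as soon as $\mu$ annihilates the polynomials in $y_1+iy_2$ of degree at most $n$. So for $\xi_1<0$ the polynomials in \eqref{eq:exp} can be chosen holomorphic, which gives $\rho_K\le b$. Thus $\rho_K$ is the normal derivative of Green's function, and $\omega_K=\rho_K/(2\pi)$ is the equilibrium density.

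\medskip
\emph{Projections.} Let $K_\theta$ be the orthogonal projection of $K\in\cK$ onto the plane spanned by $\nu$ and $\theta$. The restriction of $G_K$ to the null cone of this plane belongs to $\cU_{K_\theta}$. Therefore
\begin{equation}\label{eq:proj}
\rho_K(\theta)\ge\rho_{K_\theta}(\theta).
\end{equation}

\medskip
\emph{Balls and ellipsoids.} By \eqref{eq:rho} and \eqref{eq:proj}, $\rho\equiv1$ for the unit ball. Let $K$ be the image of the unit ball under an invertible linear map $A$. It is classical that on the boundary of an ellipsoid every polynomial agrees with a harmonic polynomial of no larger degree. So composition with $A$ identifies the restrictions of $\cH_n$ to the two boundaries. Hence the constant in Theorem \ref{thm:main} is $|A^{-1}v|$. By Theorem \ref{thm:eq}(a), $\omega_K\,d\sigma$ is the image of the uniform distribution on the sphere, which is the Newtonian equilibrium measure of $K$.

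\medskip
\emph{A body for which $\omega_K$ is not Newtonian.} Let $d=3$, let $r=|y|$, and let $t$ be the angle from the north pole. For small $\eps>0$ consider the convex body
\[
K=\{r\le1+\eps P_3(\cos t)\},\qquad P_3(\cos t)=\tfrac18(3\cos t+5\cos3t),
\]
where $P_3$ is the Legendre polynomial. Let $x$ be its north pole. Every projection $K_\theta$ is a meridian section. Green's function of the exterior of this section, and the Newtonian equilibrium potential of $K$, are respectively
\[
\log r-\frac\eps8\Big(\frac{3\cos t}r+\frac{5\cos3t}{r^3}\Big)+O(\eps^2)\quad\text{and}\quad\frac1r+\eps\frac{P_3(\cos t)}{r^4}+O(\eps^2).
\]
Indeed, the main terms are harmonic and have the correct boundary values up to $O(\eps^2)$ in every $C^j$ norm. By Schauder's estimates, the errors are $O(\eps^2)$ in $C^1$ up to the boundary.

The first function has normal derivative $1+\frac54\eps+O(\eps^2)$ at $x$. By \eqref{eq:proj},
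\[
4\pi\,\omega_K(x)\ge1+\tfrac52\eps+O(\eps^2).
\]
The second shows that $4\pi$ times the Newtonian equilibrium density at $x$ is $1+2\eps+O(\eps^2)$. So for small $\eps$ the harmonic Fekete points of $K$ do not follow the electrostatic distribution.

\end{document}
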